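\documentclass[twoside, 10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper, total={5.5in, 8in}]{geometry}
\usepackage{enumitem}
\setenumerate{label={\rm\roman*)}}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\ex}{\mathbf{E}}
\DeclareMathOperator{\Eta}{\mathbf{H}}
\DeclareMathOperator{\pr}{\mathbf{P}}
\newcommand{\given}{\mathbin{|}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{\large\bf The sharp entropic sum-product inequality in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X,X'$ be independent and identically distributed discrete random variables of finite entropy in a field of characteristic zero. We prove that
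$$2\Eta(X+X')+\Eta(XX')\ge 4\Eta(X)-O\bigl(\log(2+\Eta(X))\bigr),$$
which settles a conjecture made by Li for real random variables. It follows that one of $\Eta(X+X')$ and $\Eta(XX')$ is at least $\frac43\Eta(X)$, up to a logarithmic error. The previous best coefficient was $8/7$ over $\RR$ and $10/9$ in general. Both the coefficient $4/3$ and the order of the error are optimal. The main ingredient is a bound, sharp up to logarithms, on the additive energy of a subset of $\CC^2$ that lies on few lines through the origin.
\end{abstract}

\section{Introduction}

The sum-product phenomenon of Erd\H os and Szemer\'edi~\cite{es} says that a finite set $A$ of real numbers cannot have both few sums and few products. One of its best known forms is Solymosi's inequality~\cite{solymosi}
\begin{equation}\label{eqsolymosi}
|A+A|^2\,|AA|\gg \frac{|A|^4}{\log(2|A|)},
\end{equation}
which was extended to $\CC$ by Konyagin and Rudnev~\cite{kr}. It implies that $A+A$ or $AA$ has at least $|A|^{4/3-o(1)}$ elements. Over $\RR$ this exponent has been raised several times, recently to $135/101$~\cite{zwz}, and it cannot be raised to $2$~\cite{bssz}.

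Since the work of Ruzsa~\cite{ruzsa} and Tao~\cite{tao}, many inequalities of additive combinatorics have been given versions in which a set is replaced by a discrete random variable $X$, and the logarithm of its size by the Shannon entropy
$$\Eta(X)=\sum_x\pr(X=x)\log\frac1{\pr(X=x)}.$$
Write $X'$ for an independent copy of $X$. Goh~\cite[Conjecture~18]{goh} conjectured that there is a $\delta>0$ for which
\begin{equation}\label{eqgoh}
\max\bigl\{\Eta(X+X'),\Eta(XX')\bigr\}\ge\bigl(1+\delta-o(1)\bigr)\Eta(X)
\end{equation}
holds for real-valued $X$ as $\Eta(X)\to\infty$. Li, Gavalakis, and Kontoyiannis~\cite{lgk} showed that $\delta$ can be at most $1/3$, by mixing a uniform distribution on $\{1,\ldots,n\}$ with an atom at zero.

The first lower bounds are due to Gavalakis, Goh, and Kontoyiannis~\cite[Theorems~1.3 and~1.4]{ggk}, and involve the min-entropy $\Eta_\infty(X)=-\log\max_x\pr(X=x)$. For finitely supported $X$ they proved that the left-hand side of~\eqref{eqgoh} is at least
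$$\frac{4\Eta(X)+3\Eta_\infty(X)}6-O(1)$$
over any field (with a restriction on $\Eta_\infty(X)$ in positive characteristic), and at least
$$\frac{4\Eta(X)+2\Eta_\infty(X)}5-O\bigl(\log\Eta_\infty(X)\bigr)$$
when $X$ takes nonzero real values. Li~\cite{li} then proved~\eqref{eqgoh} with $\delta=1/7$ over $\RR$ and with $\delta=1/9$ over every field of characteristic zero, and conjectured that the correct value over $\RR$ is $1/3$. Our first result confirms this, in all fields of characteristic zero.

\begin{theorem}\label{thmmax}
There is an absolute constant $K$ such that every discrete random variable $X$ of finite entropy, taking values in a field of characteristic zero, satisfies
$$\max\bigl\{\Eta(X+X'),\Eta(XX')\bigr\}\ge\frac43\Eta(X)-K\log\bigl(2+\Eta(X)\bigr).$$
\end{theorem}

This is an immediate consequence of the following entropic form of~\eqref{eqsolymosi}, proved in Section~4. For real random variables, and with an error of $o(\Eta(X))$, it was also conjectured by Li~\cite[Section~1]{li}.

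\begin{theorem}\label{thmsolymosi}
There is an absolute constant $K$ such that, for every $X$ as in Theorem~\ref{thmmax},
$$2\Eta(X+X')+\Eta(XX')\ge4\Eta(X)-K\log\bigl(2+\Eta(X)\bigr).$$
\end{theorem}

In Section~5 we adjust the example of~\cite{lgk} to show that a logarithmic error is necessary in both theorems.

\begin{theorem}\label{thmsharp}
There are a constant $c>0$ and finitely supported integer-valued random variables $X$ of arbitrarily large entropy for which
$$\max\bigl\{\Eta(X+X'),\Eta(XX')\bigr\}\le\frac43\Eta(X)-c\log\Eta(X).$$
\end{theorem}

Rearranging Theorem~\ref{thmsolymosi} gives a statement of the ``few sums, many products'' type.

\begin{corollary}\label{corfewsums}
If $X$ is as in Theorem~\ref{thmmax} and $\Eta(X+X')\le\Eta(X)+C$, then
$$\Eta(XX')\ge2\Eta(X)-2C-K\log\bigl(2+\Eta(X)\bigr).$$
\end{corollary}

For constant $C$, the lower bound $(7/6-o(1))\Eta(X)$ was obtained in~\cite[Theorem~1.6]{ggk}. For $X$ taking nonzero real values, Li~\cite{li} obtained the corollary with $6C$ in place of $2C$. Unlike those of~\cite{ggk}, our results say nothing about positive characteristic.

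Solymosi proves~\eqref{eqsolymosi} by covering $A\times A$ with lines through the origin and adding points that lie on neighbouring lines. Such pairs of points are very rare, and $\Eta(X+X')$ only controls the sums of typical pairs. We therefore need a substitute for his argument that takes all pairs into account. Write $E_+(\Gamma)$ for the \textit{additive energy} of a finite set $\Gamma$, that is, the number of solutions of $v_1+v_2=v_3+v_4$ in $\Gamma$.

\begin{theorem}\label{thmenergy}
Let $L$ and $T$ be positive integers. Suppose that $\Gamma\subseteq\CC^2\setminus\{0\}$ is covered by $L$ complex lines through the origin, each containing at most $T$ points of $\Gamma$. Then
$$E_+(\Gamma)\ll\bigl(L^3T^2+LT^3\bigr)\log^6(2LT).$$
\end{theorem}

This is sharp apart from the logarithm. Indeed, the set of points $(x,\lambda x)$ with integers $1\le x\le T$ and $1\le\lambda\le L$ has at most $4LT^2$ sums, so its energy is $\gg L^3T^2$, and its collinear quadruples contribute $\gg LT^3$.

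Theorem~\ref{thmenergy} is proved in Sections~2 and~3. We keep Solymosi's idea of grouping lines of nearby slope, but use it on the Fourier side. There, distinct lines give pairwise independent functions, and groups of nearby lines can be separated from one another by bounded Fourier multipliers.

\paragraph{Definitions and notation.}
Logarithms are to base $2$. The notations $U\ll V$ and $U=O(V)$ mean that $|U|\le CV$ for an absolute constant $C$. A prime on a random variable denotes an independent copy. We use freely the chain rule, the fact that conditioning does not increase entropy, and the following three standard facts.
\begin{enumerate}
\item If $Y$ has mass function $\nu$, then $\Eta(Y)\ge-\log\|\nu\|_2^2$.
\item (Gibbs' inequality.) For any mass function $\nu$ we have $\Eta(Y)\le-\ex\log\nu(Y)$.
\item If $Y$ takes nonnegative integer values, then $\Eta(Y)\le\log(1+\ex Y)+\log e$.
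\end{enumerate}
The \textit{slope} of a nonzero point $(z,w)\in\CC^2$ is $w/z\in\CC\cup\{\infty\}$, and for $\lambda\in\CC$ we put $\ell_\lambda=\{(z,\lambda z):z\in\CC\}$. Discs in $\CC$ are closed, and $tD$ is the disc concentric with $D$ whose radius is $t$ times as large.

\section{Fourier multipliers adapted to a set of slopes}

Throughout this section $G$ is a finitely generated additive subgroup of $\CC^2$, with the discrete topology. Thus $G\cong\ZZ^d$ for some $d$, and its dual group $\Omega$ is a torus, which we equip with its Haar probability measure $\mu$. Each $v\in G$ defines a character $\chi_v$ of $\Omega$, and we write $\widehat f(v)=\int f\overline{\chi_v}\,d\mu$. No constant below depends on $G$ or $d$.

Given a bounded function $\psi$ on $\CC\cup\{\infty\}$, define an operator $S_\psi$ on $L^2(\Omega)$ by
$$S_\psi\chi_0=0\qquad\hbox{and}\qquad S_\psi\chi_{(z,w)}=\psi(w/z)\,\chi_{(z,w)}\quad\hbox{for }(z,w)\ne0.$$
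Compactly supported functions on $\CC$ are given the value $0$ at $\infty$. For $2\le p<\infty$ we write $\|S_\psi\|_{p\to p}$ for the norm of $S_\psi$ on $L^p(\Omega)$. The goal of this section is a partition of unity that divides any given set of slopes into small groups, and for which these norms are small on average.

We need one classical result. It combines the H\"ormander--Mikhlin theorem, which bounds the multiplier norm on $L^p(\RR^4)$, with de Leeuw's theorem that a bounded continuous multiplier has the same norm on the Bohr compactification of $\RR^4$. (The map $\pi$ below identifies functions on $\Omega$ with functions on the Bohr compactification having frequencies in $\pi(G)$.)

\begin{theorem}[{\cite[Theorem~6.2.7]{grafakos} and~\cite{deleeuw}}]\label{thmmikhlin}
Let $m:\RR^4\to\CC$ be smooth, with $|\partial^\kappa m(x)|\le A|x|^{-|\kappa|}$ for all $x\ne0$ and all multi-indices $\kappa$ with $0\le|\kappa|\le3$. Let $\pi:G\to\RR^4$ be an injective homomorphism. Then for $2\le p<\infty$ and every trigonometric polynomial $f$ on $\Omega$,
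$$\Bigl\|\sum_{v\in G}m\bigl(\pi(v)\bigr)\widehat f(v)\chi_v\Bigr\|_p\ll pA\|f\|_p.$$
\end{theorem}

For a disc $D$ of radius $\rho>0$ and a smooth function $u$ on $\CC=\RR^2$, let
$$\|u\|_D=\sum_{|\kappa|\le3}\frac{\rho^{|\kappa|}}{\kappa!}\sup_{4D}|\partial^\kappa u|.$$
Leibniz's rule shows that $\|u_1u_2\|_D\le\|u_1\|_D\|u_2\|_D$.

\begin{lemma}\label{lembump}
If $\psi$ is smooth and vanishes outside $4D$, then $\|S_\psi\|_{p\to p}\ll p\|\psi\|_D$ for all $2\le p<\infty$.
\end{lemma}

\begin{proof}
Let $D$ have centre $a$ and radius $\rho$, and identify $\CC^2$ with $\RR^4$. Put $m(z,w)=\psi(a+\rho w/z)$ for $z\ne0$, and $m(0,w)=0$. This function is homogeneous of degree zero and vanishes where $|w|>4|z|$. Hence it is smooth away from the origin, and
$$|\partial^\kappa m(x)|\ll\|\psi\|_D\,|x|^{-|\kappa|}\qquad(|\kappa|\le3).$$
Fix a smooth function $\zeta$ on $\RR^4$ that vanishes near the origin and equals $1$ outside the unit ball. The smooth functions $m(x)\zeta(x/\tau)$ obey the same estimates, uniformly in $\tau>0$.

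Let $\pi(z,w)=\bigl(z,(w-az)/\rho\bigr)$, so that $m(\pi(z,w))=\psi(w/z)$ for $(z,w)\neq0$. Given a trigonometric polynomial $f$, choose $\tau$ less than $|\pi(v)|$ for every nonzero frequency $v$ of $f$. Theorem~\ref{thmmikhlin} then gives $\|S_\psi f\|_p\ll p\|\psi\|_D\|f\|_p$. This extends to all $f\in L^p(\Omega)$ by density, since $S_\psi$ is continuous on $L^2(\Omega)$.
\end{proof}

Real slopes could simply be cut into consecutive groups. For complex slopes we use a standard greedy clustering instead.

\begin{lemma}\label{lempartition}
There is an absolute constant $C_1\ge1$ with the following property. Let $\Lambda\subseteq\CC$ have $L$ elements and let $W$ be an integer with $2\le W\le L$. Then there are functions $\psi_1,\ldots,\psi_{n+1}:\CC\cup\{\infty\}\to[0,1]$, with $n\le L/W$, such that
\begin{enumerate}
\item $\psi_1+\cdots+\psi_{n+1}=1$;
\item each $\psi_j$ is nonzero at only $O(W)$ points of $\Lambda$; and
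\item $\sum_j\|S_{\psi_j}\|_{p\to p}\le C_1pL/W$ for all $2\le p<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\Lambda_1=\Lambda$. As long as $|\Lambda_j|\ge W$, let $D_j$ be a disc of least radius containing at least $W$ points of $\Lambda_j$, and set $\Lambda_{j+1}=\Lambda_j\setminus3D_j$. The process ends after $n\le L/W$ steps, with $|\Lambda_{n+1}|<W$. Let $D_j$ have centre $a_j$ and radius $\rho_j$. Since $W\ge2$ and the sets $\Lambda_j$ decrease, we have $0<\rho_1\le\cdots\le\rho_n$.

Fix a smooth $\phi:\CC\to[0,1]$ with $\phi(\lambda)=1$ for $|\lambda|\le3$ and $\phi(\lambda)=0$ for $|\lambda|\ge4$. Put $\phi_j(\lambda)=\phi\bigl((\lambda-a_j)/\rho_j\bigr)$, and define
$$\psi_j=\phi_j\prod_{k<j}(1-\phi_k)\quad(j\le n),\qquad\psi_{n+1}=\prod_{k\le n}(1-\phi_k).$$
The sum in (i) telescopes to $1$. If $\lambda\in\Lambda$ and $\psi_j(\lambda)\ne0$, then $\lambda\in\Lambda_j$, and if $j\le n$ then also $\lambda\in4D_j$. The disc $4D_j$ is covered by $O(1)$ discs of radius $\rho_j/2$, and by minimality each of these contains fewer than $W$ points of $\Lambda_j$. This proves (ii).

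For (iii), a second telescoping sum gives, for $j\le n$,
\begin{equation}\label{eqtelescope}
\psi_j=\phi_j-\sum_{i<j}\psi_{ij},\qquad\hbox{where}\qquad\psi_{ij}=\phi_i\phi_j\prod_{i<k<j}(1-\phi_k).
\end{equation}
The function $\psi_{ij}$ is smooth and vanishes outside $4D_i$. We claim that, for each fixed $i$,
\begin{equation}\label{eqclaim}
\sum_{i<j\le n}\|\psi_{ij}\|_{D_i}\ll1.
\end{equation}

If $j<k$, then $D_k$ contains a point outside $3D_j$, so $|a_k-a_j|>3\rho_j-\rho_k$. In particular $|a_k-a_j|>\rho_j$ whenever $\rho_k\le2\rho_j$. Let $\mathcal N$ be the set of $k>i$ for which $4D_k$ meets $4D_i$. For an integer $s\ge0$, consider those $k\in\mathcal N$ with $2^s\rho_i\le\rho_k<2^{s+1}\rho_i$. Their centres are $2^s\rho_i$-separated and lie within $12\cdot2^s\rho_i$ of $a_i$, so there are $O(1)$ of them. Summing over $s$ yields
$$\sum_{k\in\mathcal N}\frac{\rho_i}{\rho_k}\ll1.$$
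For $k>i$ put $c_k=\phi_k(a_i)\in[0,1]$ and $e_k=\|\phi_k-c_k\|_{D_i}$. Then $e_k\ll\rho_i/\rho_k$ for $k\in\mathcal N$, and $e_k=0$ otherwise. Hence $\sum_{k>i}e_k\ll1$. Moreover
$$\|\phi_k\|_{D_i}\le x_k:=c_k+e_k\qquad\hbox{and}\qquad\|1-\phi_k\|_{D_i}\le y_k:=1-c_k+e_k.$$
Because $x_k,y_k\ge0$ and $x_k+y_k\ge1$, downward induction on $l$ shows that
$$\sum_{l\le j\le n}x_j\prod_{l\le k<j}y_k\le\prod_{l\le k\le n}(x_k+y_k)\qquad(i<l\le n).$$
Take $l=i+1$. By submultiplicativity and the bound $\|\phi_i\|_{D_i}\ll1$, the left-hand side of~\eqref{eqclaim} is $\ll\prod_{k>i}(1+2e_k)\ll1$, as claimed.

Lemma~\ref{lembump}, \eqref{eqtelescope}, and~\eqref{eqclaim} now give $\sum_{j\le n}\|S_{\psi_j}\|_{p\to p}\ll pn$. Finally, by (i),
$$S_{\psi_{n+1}}f=f-\int f\,d\mu-\sum_{j\le n}S_{\psi_j}f,$$
so the last operator has norm at most $2+O(pn)$. This proves (iii).
\end{proof}

\section{Additive energy on lines through the origin}

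In this section we prove Theorem~\ref{thmenergy}, keeping the notation $G$, $\Omega$, $\mu$. For $\lambda\in\CC$, a \textit{$\lambda$-function} is a bounded Borel function on $\Omega$ that is invariant under translation by the annihilator of the subgroup $G\cap\ell_\lambda$. The characters $\chi_v$ with $v\in G\cap\ell_\lambda$ are examples, and any bounded Borel function of a $\lambda$-function is another one.

The Fourier coefficients of a $\lambda$-function $g$ vanish outside $G\cap\ell_\lambda$. Therefore
\begin{equation}\label{eqeigen}
S_\psi g=\psi(\lambda)\Bigl(g-\int g\,d\mu\Bigr).
\end{equation}
Since distinct lines meet only at the origin, Parseval's identity also gives
\begin{equation}\label{eqindependent}
\int g_1\overline{g_2}\,d\mu=\int g_1\,d\mu\int\overline{g_2}\,d\mu
\end{equation}
when $g_1$ is a $\lambda_1$-function, $g_2$ is a $\lambda_2$-function, and $\lambda_1\ne\lambda_2$.

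The next proposition is the heart of the argument. It resembles the Szemer\'edi--Trotter bound~\cite{st} on the number of points lying on $t$ lines. As in the proof of that bound in~\cite{cegsw}, we partition the problem and count pairs within each part, but here the partition takes place in frequency space. Playing an $L^p$ triangle inequality against $L^2$ orthogonality is a familiar device in harmonic analysis; compare~\cite[Lemma~6.1]{tvv}.

\begin{proposition}\label{proptail}
Let $\Lambda\subseteq\CC$ have $L$ elements and let $\eps>0$. For each $\lambda\in\Lambda$ let $g_\lambda$ be a $\lambda$-function with $|g_\lambda|\le1$ and $\mu(g_\lambda\ne0)\le\eps$, and put
$$\Phi=\sum_{\lambda\in\Lambda}\Bigl(g_\lambda-\int g_\lambda\,d\mu\Bigr).$$
Then for $2\le p<\infty$ and $t\ge4C_1p$,
\begin{equation}\label{eqtail}
\mu\bigl(|\Phi|>t\bigr)\ll\frac{pL^2\eps^2}{t^3}+2^{-p}.
\end{equation}
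Consequently,
\begin{equation}\label{eqfourth}
\|\Phi\|_4^4\ll p^2L\eps+pL^3\eps^2+2^{-p}L^4.
\end{equation}
\end{proposition}

\begin{proof}
Since $|\Phi|\le2L$, we may assume in~\eqref{eqtail} that $t\le2L$. Then $W=\lceil4C_1pL/t\rceil$ satisfies $2\le W\le L$ and $W\ll pL/t$. Let $\psi_1,\ldots,\psi_{n+1}$ be given by Lemma~\ref{lempartition}, let $\Theta_j=\{\lambda\in\Lambda:\psi_j(\lambda)\ne0\}$, and set
$$b_j=\sum_{\lambda\in\Theta_j}g_\lambda\qquad\hbox{and}\qquad N_j=\sum_{\lambda\in\Theta_j}\one_{\{g_\lambda\ne0\}}.$$
As the $\psi_j$ sum to $1$, equation~\eqref{eqeigen} gives $\Phi=\sum_jS_{\psi_j}b_j$. We split this as $\Phi=\Phi_1+\Phi_2$, where
$$\Phi_1=\sum_jS_{\psi_j}\bigl(b_j\one_{\{N_j\le1\}}\bigr)\qquad\hbox{and}\qquad\Phi_2=\sum_jS_{\psi_j}\bigl(b_j\one_{\{N_j\ge2\}}\bigr).$$

We have $|b_j|\le N_j$, so each function $b_j\one_{\{N_j\le1\}}$ is bounded by $1$. Thus $\|\Phi_1\|_p\le C_1pL/W\le t/4$, and Markov's inequality gives $\mu(|\Phi_1|>t/2)\le2^{-p}$.

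Next let $u_j=b_j\one_{\{N_j\ge2\}}$, so that $|u_j|^2\le2N_j(N_j-1)$. By~\eqref{eqindependent} the events $\{g_\lambda\ne0\}$ are pairwise independent, whence
$$\|u_j\|_2^2\le2|\Theta_j|^2\eps^2\ll W^2\eps^2.$$
For $v\ne0$ the coefficient $\widehat{\Phi_2}(v)$ is a convex combination of the numbers $\widehat{u_j}(v)$, and $\widehat{\Phi_2}(0)=0$. So $|\widehat{\Phi_2}(v)|^2\le\sum_j|\widehat{u_j}(v)|^2$ for every $v$, and
$$\|\Phi_2\|_2^2\le\sum_{j\le n+1}\|u_j\|_2^2\ll LW\eps^2\ll\frac{pL^2\eps^2}t.$$
Hence $\mu(|\Phi_2|>t/2)\ll pL^2\eps^2/t^3$, which proves~\eqref{eqtail}.

The terms of the sum defining $\Phi$ are orthogonal by~\eqref{eqindependent}, so $\|\Phi\|_2^2\le L\eps$. Let $t_0=4C_1p$. With $t$ running over those of the numbers $t_0,2t_0,4t_0,\ldots$ that are at most $2L$, we have
$$\|\Phi\|_4^4\le t_0^2\|\Phi\|_2^2+\sum_t(2t)^4\mu\bigl(|\Phi|>t\bigr)\ll p^2L\eps+\sum_t\bigl(pL^2\eps^2t+2^{-p}t^4\bigr),$$
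and~\eqref{eqfourth} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmenergy}]
After an invertible linear change of coordinates, the lines are $\ell_\lambda$ for $\lambda$ in a set $\Lambda\subseteq\CC$ of size $L$. Let $G$ be the group generated by $\Gamma$, and put
$$f_\lambda=\sum_{v\in\Gamma\cap\ell_\lambda}\chi_v\qquad\hbox{and}\qquad f=\sum_{\lambda\in\Lambda}f_\lambda,$$
so that $E_+(\Gamma)=\|f\|_4^4$. Each $f_\lambda$ is a $\lambda$-function with $|f_\lambda|\le T$ and $\|f_\lambda\|_2^2\le T$. It has mean zero because $0\notin\Gamma$.

Let $h$ run over the powers of two with $1\le h<2T$, and define
$$g_{\lambda,1}=f_\lambda\one_{\{|f_\lambda|\le1\}},\qquad g_{\lambda,h}=h^{-1}f_\lambda\one_{\{h/2<|f_\lambda|\le h\}}\quad(h\ge2).$$
These are $\lambda$-functions bounded by $1$. We have $\mu(g_{\lambda,h}\ne0)\le4T/h^2$, trivially for $h=1$ and by Chebyshev's inequality for $h\ge2$. Since $f_\lambda=\sum_hhg_{\lambda,h}$ has mean zero,
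$$f=\sum_hh\Phi^{(h)},\qquad\hbox{where}\qquad\Phi^{(h)}=\sum_{\lambda\in\Lambda}\Bigl(g_{\lambda,h}-\int g_{\lambda,h}\,d\mu\Bigr).$$
Applying~\eqref{eqfourth} with $\eps=4T/h^2$ and $p=4\log(2LT)$ gives
$$\bigl\|h\Phi^{(h)}\bigr\|_4^4\ll p^2LTh^2+pL^3T^2+1\ll p^2\bigl(LT^3+L^3T^2\bigr).$$
There are at most $p$ values of $h$, so the triangle inequality in $L^4(\Omega)$ yields $\|f\|_4^4\ll p^6(LT^3+L^3T^2)$.
\end{proof}

\section{Solymosi's inequality for entropy}

We now deduce Theorem~\ref{thmsolymosi} by bounding the entropy of a sum of two random points of the plane from below and from above.

Let $P$ be a finitely supported random point of $\CC^2\setminus\{0\}$, and let $R$ be its slope. Define nonnegative random variables $\alpha_P$ and $\beta_P$ by setting, on the event $\{P=v,\,R=\lambda\}$,
$$\alpha_P=-\log\pr(R=\lambda)\qquad\hbox{and}\qquad\beta_P=-\log\pr(P=v\given R=\lambda).$$
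Then $\ex(\alpha_P+\beta_P)=\Eta(P)$. These two quantities play the roles of $\log L$ and $\log T$. To pass from sets to distributions we split into dyadic level sets at logarithmic cost, as Li~\cite{li} does in one dimension.

\begin{lemma}\label{lemplanar}
For $P$ as above,
$$\Eta(P+P')\ge\Eta(P)+\ex\min\{2\alpha_P,\beta_P\}-O\bigl(\log(2+\Eta(P))\bigr).$$
\end{lemma}

\begin{proof}
Let $I=\lfloor\alpha_P\rfloor$, $J=\lfloor\beta_P\rfloor$, and $Y=(I,J)$. These are functions of $P$. Since $\ex(I+J)\le\Eta(P)$, both $\Eta(Y)$ and $\ex\log(I+J+3)$ are $O\bigl(\log(2+\Eta(P))\bigr)$.

Suppose that $y=(i,j)$ has probability $q_y=\pr(Y=y)>0$. Let $\nu_y$ be the mass function of $P$ given $Y=y$, and let $\Gamma_y$ be its support. Every slope occurring in $\Gamma_y$ is taken by $R$ with probability greater than $2^{-i-1}$, so at most $2^{i+1}$ slopes occur. In the same way, $\Gamma_y$ has at most $2^{j+1}$ points of each slope. Also $\nu_y\le2^{-i-j}/q_y$ everywhere. Theorem~\ref{thmenergy} therefore gives
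\begin{equation}\label{eqlevel}
\|\nu_y*\nu_y\|_2^2\le\frac{E_+(\Gamma_y)}{2^{4i+4j}q_y^4}\ll\frac{(i+j+3)^6}{q_y^4}\,2^{-i-j-\min\{2i,j\}}.
\end{equation}
By Parseval's identity and the Cauchy--Schwarz inequality, any two values $y,z$ of $Y$ satisfy $\|\nu_y*\nu_z\|_2^2\le\|\nu_y*\nu_y\|_2\|\nu_z*\nu_z\|_2$. Hence
\begin{align*}
\Eta(P+P')&\ge\Eta(P+P'\given Y,Y')\ge-\sum_{y,z}q_yq_z\log\|\nu_y*\nu_z\|_2^2\\
&\ge-\sum_yq_y\log\|\nu_y*\nu_y\|_2^2\\
&\ge\ex\bigl(I+J+\min\{2I,J\}\bigr)-4\Eta(Y)-6\,\ex\log(I+J+3)-O(1),
\end{align*}
where the last step uses~\eqref{eqlevel}. Replacing $I$ and $J$ by $\alpha_P$ and $\beta_P$ changes the first term by $O(1)$.
\end{proof}

It remains to choose $P$. Its coordinates may be dependent, but each must have exactly the distribution of $X$. We take $P$ to be a row of a random matrix of rank one, built from conditionally independent trials as in~\cite{tao,goh}. The matrix is transposed when necessary to make the slope of its rows unlikely, which prevents any loss from the minimum in Lemma~\ref{lemplanar}.

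\begin{lemma}\label{lemcoupling}
Let $X$ be finitely supported in $\CC\setminus\{0\}$. There is a random point $P=(P_1,P_2)$ such that $P_1$ and $P_2$ are each distributed as $X$, and
$$\Eta(P)+\ex\min\{\alpha_P,\beta_P\}\ge4\Eta(X)-\Eta(XX')-3.$$
\end{lemma}

\begin{proof}
Let $\nu$ be the mass function of $X$. Define a random matrix $M$ by
$$\pr(M=m)=\frac{\nu(a)\nu(b)\nu(c)\nu(d)}{\pr(XX'=ad)}\qquad\hbox{for}\qquad m=\begin{pmatrix}a&b\\c&d\end{pmatrix},$$
where $a,b,c,d$ lie in the support of $X$ and $ad=bc$. The two diagonals of $M$ are copies of $(X,X')$ that are conditionally independent given their common product. Thus every entry of $M$ is distributed as $X$, and
\begin{equation}\label{eqmatrix}
\Eta(M)=4\Eta(X)-\Eta(XX').
\end{equation}
The law of $M$ is unchanged by swapping the rows, by swapping the columns, and by transposition.

Put $r(m)=b/a=d/c$ and $s(m)=c/a=d/b$. Transposition exchanges $r$ and $s$. Swapping the rows fixes $r$ and inverts $s$, while swapping the columns inverts $r$ and fixes $s$. It follows that the mass function $\omega$ of $r(M)$ satisfies $\omega(\lambda)=\omega(1/\lambda)$, and hence that both swaps preserve $\omega(r(m))$ and $\omega(s(m))$.

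Let $N=M$ if $\omega(r(M))\le\omega(s(M))$, and let $N$ be the transpose of $M$ otherwise. Then $\Eta(N)\ge\Eta(M)-1$, and
\begin{equation}\label{eqlawN}
\pr(N=m)=\pr(M=m)\Bigl(\one_{\{\omega(r(m))\le\omega(s(m))\}}+\one_{\{\omega(r(m))<\omega(s(m))\}}\Bigr).
\end{equation}
This law is again invariant under both swaps, so the four entries of $N$ are identically distributed. The top left entries of $N$ and $M$ agree, so every entry of $N$ is distributed as $X$.

Let $P$ and $Q$ be the first and second rows of $N$. They have the same slope $R=r(N)$, and $Q=s(N)P$. By~\eqref{eqlawN} we have $\pr(R=\lambda)\le2\omega(\lambda)$ for all $\lambda$. Therefore
\begin{equation}\label{eqratio}
-\log\omega\bigl(s(N)\bigr)\le-\log\omega(R)\le\alpha_Q+1.
\end{equation}
Now condition on $P=v$, where $v$ has slope $\lambda$, and apply Gibbs' inequality to $Q$ with the mass function
$$\sigma v\longmapsto\frac12\,\omega(\sigma)+\frac12\pr(Q=\sigma v\given R=\lambda)\qquad(\sigma\in\CC\setminus\{0\}).$$
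Averaging over $v$ and using~\eqref{eqratio}, we obtain
$$\Eta(Q\given P)\le1+\ex\min\bigl\{-\log\omega(s(N)),\beta_Q\bigr\}\le2+\ex\min\{\alpha_Q,\beta_Q\}.$$
Since $P$ and $Q$ have the same law, the last expectation equals $\ex\min\{\alpha_P,\beta_P\}$. The lemma follows from~\eqref{eqmatrix}, because $\Eta(P)+\Eta(Q\given P)=\Eta(N)\ge\Eta(M)-1$.
\end{proof}

We can now finish the proof. The two reductions at the end, which deal with an atom at zero and with infinite support, appear in~\cite{li}; we give the short arguments in full.

\begin{proof}[Proof of Theorems~\ref{thmmax} and~\ref{thmsolymosi}]
Write $\Sigma(X)=2\Eta(X+X')+\Eta(XX')$. The maximum in Theorem~\ref{thmmax} is at least $\Sigma(X)/3$, so it is enough to prove Theorem~\ref{thmsolymosi}.

Suppose first that $X$ is finitely supported and never zero. Its support generates a finitely generated extension of $\QQ$, which embeds in $\CC$, so we may assume that $X$ is complex-valued. Let $P$ be given by Lemma~\ref{lemcoupling}. Each coordinate of $P+P'$ is distributed as $X+X'$, and $\Eta(P)\le2\Eta(X)$. By subadditivity and Lemmas~\ref{lemplanar} and~\ref{lemcoupling},
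$$2\Eta(X+X')\ge\Eta(P+P')\ge4\Eta(X)-\Eta(XX')-K_0\log\bigl(2+\Eta(X)\bigr)$$
for an absolute constant $K_0$.

Next let $X$ be any finitely supported random variable, and let $q=\pr(X\ne0)$. We may assume that $q>0$. Let $Z$ have the law of $X$ given $X\ne0$, so that $q\Eta(Z)\le\Eta(X)\le q\Eta(Z)+1$. Conditioning on which of $X$ and $X'$ vanish gives
$$\Eta(X+X')\ge q^2\Eta(Z+Z')+2q(1-q)\Eta(Z)\qquad\hbox{and}\qquad\Eta(XX')\ge q^2\Eta(ZZ').$$
By the first case,
$$\Sigma(X)\ge q^2\Sigma(Z)+4q(1-q)\Eta(Z)\ge4q\Eta(Z)-K_0q^2\log\bigl(2+\Eta(Z)\bigr).$$
Concavity of the logarithm gives $q\log(2+\Eta(Z))\le\log(2+q\Eta(Z))\le\log(2+\Eta(X))$. So the theorem holds for $X$ with $K=K_0+4$.

Finally let $X$ be discrete with finite entropy. Choose finite sets $A_n$ increasing to its support, and let $X_n$ have the law of $X$ given $X\in A_n$. Then $\Eta(X_n)\to\Eta(X)$. Conditioning on whether $X$ and $X'$ both lie in $A_n$ shows that $\Sigma(X)\ge\pr(X\in A_n)^2\,\Sigma(X_n)$, and we conclude by letting $n\to\infty$.
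\end{proof}

\section{Optimality of the error term}

We use the example of~\cite{lgk} with a slightly smaller atom at zero. The logarithmic saving comes from Erd\H os's multiplication table theorem~\cite{erdos} (see also~\cite{ford}): there is a constant $\gamma>0$ such that, for $n\geq2$, the number of distinct products of two elements of $\{1,\ldots,n\}$ is $O\bigl(n^2/(\log n)^\gamma\bigr)$.

\begin{proof}[Proof of Theorem~\ref{thmsharp}]
Let $n$ be large, and put
$$u=\log n\qquad\hbox{and}\qquad q=\frac23+\frac{\gamma\log u}{6u}.$$
Let $X$ be uniform on $\{1,\ldots,n\}$ with probability $q$, and zero otherwise. Then $\Eta(X)=qu+O(1)$. The sum $X+X'$ is nonzero with probability $q(2-q)$ and takes at most $2n$ nonzero values, so
$$\Eta(X+X')-\frac43\Eta(X)\le q\Bigl(\frac23-q\Bigr)u+O(1)\le-\frac\gamma9\log u+O(1).$$
The product $XX'$ is nonzero with probability $q^2$, so $\Eta(XX')\le q^2(2u-\gamma\log u)+O(1)$. Hence
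$$\Eta(XX')-\frac43\Eta(X)\le q\Bigl(\frac13-q\Bigr)\gamma\log u+O(1)\le-\frac{2\gamma}9\log u+O(1).$$
Since $\log\Eta(X)=\log u+O(1)$, we may take $c=\gamma/10$.
\end{proof}

\end{document}
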